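\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\X}{\mathcal X}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\m}{\mathbf m}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title[Seifert fibered surgeries and real characters]{Seifert fibered surgeries on hyperbolic knots have denominator at most two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

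\begin{abstract}
Let $M$ be a one-cusped hyperbolic $3$-manifold. We show that a lens space filling and a small Seifert fibered filling of $M$ are at distance at most two, which is sharp. In particular, every Seifert fibered surgery on a hyperbolic knot in $S^3$ is integral or half-integral. When the distance is two, we show that both intermediate fillings are non-hyperbolic. The proofs compare the Culler--Shalen count of complex characters with a signed count of real characters.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
A Dehn surgery on a hyperbolic knot $K\subset S^3$ is {\it exceptional} if the result is not hyperbolic. Non-integral exceptional surgeries are scarce. They never yield reducible manifolds~\cite{GL87} or lens spaces~\cite{CGLS}, and those which yield toroidal manifolds~\cite{GL95} or manifolds with finite fundamental group~\cite{BZ96} are half-integral. What remains is the case of atoroidal Seifert fibered spaces. A long-standing conjecture asserts that all Seifert fibered surgeries on hyperbolic knots are integral (see~\cite{Gor98}). The best general bound on the denominator that we know of is $8$, which follows from the theorem of Lackenby and Meyerhoff on arbitrary exceptional fillings~\cite{LM13}. For results on other Seifert fibered fillings, and on other pairs of fillings, see~\cite{BZ98,BCSZ}.

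By the Montesinos trick~\cite{Mon73}, this is also a question about unknotting. An unknotting arc for a knot $L$ lifts to a knot in $S^3$ with a half-integral surgery to the double branched cover $\Sigma(L)$. Donald, McCoy and Vafaee determined the geometric type of the lift for unknotting crossings in alternating diagrams~\cite{DMV}. They show, for instance, that it is a torus knot exactly when $L$ is a 2-bridge knot. One direction of this is explained by the Cyclic Surgery Theorem, which needs neither a diagram nor a symmetry. The aim of this paper is to obtain a constraint of the same generality for the next class of links, the Montesinos links, whose double branched covers are Seifert fibered.

\begin{defn}
A {\em hyperbolic knot manifold} is a compact, connected, orientable $3$-manifold $M$ with torus boundary whose interior has a complete hyperbolic metric of finite volume. We write $M(\gamma)$ for the filling along a slope $\gamma$, and $\Delta$ for the distance between slopes. A slope $\gamma$ is {\em cyclic} if $\pi_1M(\gamma)$ is finite cyclic, possibly trivial. It is {\em small Seifert} if $M(\gamma)$ is a rational homology sphere which is Seifert fibered over $S^2$ with at most three exceptional fibers.
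\end{defn}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $M$ be a hyperbolic knot manifold with a cyclic slope $\mu$ and a small Seifert slope $r$. Then $\Delta(\mu,r)\le 2$.
\end{thm}

\begin{rmk}
The bound is attained. On the $(-2,3,7)$-pretzel knot, the slope $19$ is cyclic and the slope $17$ is small Seifert~\cite{BH96}. When $\pi_1M(r)$ is finite, Theorem~\ref{thm:main} is due to Boyer and Zhang~\cite{BZ96}.
\end{rmk}

In the case of equality there are two further exceptional slopes.

\begin{prop}\label{prop:two}
If $\Delta(\mu,r)=2$ in Theorem~\ref{thm:main}, then neither of the two slopes at distance one from both $\mu$ and $r$ gives a hyperbolic filling.
\end{prop}

For knots in $S^3$ these results take the following form.

\begin{cor}\label{cor:knots}
Suppose that $S^3_{p/q}(K)$ is Seifert fibered. If $q\ge3$, then $K$ is a torus knot (possibly trivial) or a cable of a torus knot.
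\end{cor}
\begin{proof}
For satellite knots this is a result of Miyazaki and Motegi~\cite{MM97}. If $K$ were hyperbolic, then the rational homology sphere $S^3_{p/q}(K)$ would be irreducible and atoroidal~\cite{GL87,GL95}. The slope $p/q$ would then be small Seifert, contrary to Theorem~\ref{thm:main}.
\end{proof}

The Montesinos trick turns Corollary~\ref{cor:knots} and Proposition~\ref{prop:two} into statements about arbitrary diagrams.

\begin{cor}
\begin{enumerate}[(i)]
\item If a rational tangle replacement of distance at least three turns a Montesinos link into the unknot, then its core arc lifts to a torus knot or a cable of a torus knot.
\item Let $c$ be an unknotting crossing in any diagram of a Montesinos knot with three rational tangles. If the unknotting arc lifts to a hyperbolic knot, then neither smoothing of $c$ has a hyperbolic double branched cover.
\end{enumerate}
\end{cor}

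We do not prove the integrality conjecture itself: half-integral slopes remain open. By the example above, excluding them requires a property of $S^3$ which fails for lens spaces.

Here is the idea of the proof. Culler--Shalen theory~\cite{CS83,CGLS} expresses the number of characters of $M(r)$ in terms of the ideal points of the character variety of $M$. For small Seifert fibered spaces this number is unbounded, so the argument for finite fillings does not apply. However, all of these characters are real. We orient the real points of the character variety of $M$, and show that the characters of $M(r)$ all count with the same sign. Their number can therefore be computed a second time, as an intersection number on a real surface. For $\Delta(\mu,r)\ge3$, the two answers leave no room for the non-real characters near the hyperbolic structure.

Several ingredients have precedents. Signed counts of $SU(2)$ characters go back to Casson and Lin~\cite{Lin92}, and the orientation of curves of such characters to Heusener~\cite{Heu03}. For $SU(2)$ characters of Seifert fibered homology spheres, the agreement of signs is due to Fintushel and Stern~\cite{FS90}. Culler and Dunfield applied arcs of $SL_2(\R)$ characters to Dehn filling~\cite{CD18}. Dunfield and Rasmussen combined the $SU(2)$ and $SL_2(\R)$ counts by resolving the reducible characters~\cite{DR}, and we borrow this idea. The resolution we use is modelled on that of Seshadri and Nori for moduli of vector bundles~\cite{Ses77}. The squares of our functions $s_\gamma$ appear in the work of Dunfield~\cite{Dun99}.

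In Section~\ref{sec:characters} we construct the resolved character variety and control its ends. In Section~\ref{sec:real} we orient its real points, compute the signs, and prove Theorem~\ref{thm:main} and Proposition~\ref{prop:two}.

\section{Characters and their boundary values}\label{sec:characters}
From now on $M$, $\mu$ and $r$ are as in Theorem~\ref{thm:main}, and $q=\Delta(\mu,r)\ge2$. We write $\Gamma=\pi_1M$ and $Y=M(r)$. Note that $b_1(M)=1$, and that neither $M(\mu)$ nor $Y$ contains a closed orientable incompressible surface of positive genus. By the Cyclic Surgery Theorem, $Y$ has exactly three exceptional fibers. After orienting $\mu$ and $r$ suitably, we can choose a basis $\mu,\nu$ of $\pi_1\partial M$ with
\[r=p\mu+q\nu,\qquad 1\le p\le q/2.\]
Call a slope {\em intermediate} if it is at distance one from both $\mu$ and $r$. For $q=2$ the intermediate slopes are $\nu$ and $\nu+\mu$. For $q\ge3$ the only one is $\nu$ if $p=1$, and there is none if $p>1$.

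We need two results on incompressible surfaces. The first is \cite[Theorem~2.0.3]{CGLS}. The second combines \cite[Theorem~1]{Wu92} with \cite[Theorem~2.4.3]{CGLS}.

\begin{thm}[Culler--Gordon--Luecke--Shalen]\label{thm:CGLS}
Let $\gamma$ be a boundary slope of $M$. Then either $M(\gamma)$ is Haken, a connected sum of two lens spaces, or $S^1\times S^2$, or else $M$ contains a closed incompressible surface which stays incompressible in $M(\delta)$ whenever $\Delta(\gamma,\delta)>1$.
\end{thm}

It follows that neither $\mu$ nor $r$ is a boundary slope.

\begin{thm}[Wu, Culler--Gordon--Luecke--Shalen]\label{thm:Wu}
Let $A\ne T^2\times I$ be a compact, orientable, irreducible $3$-manifold, and let $T$ be a torus component of $\partial A$ such that $\partial A\setminus T$ is incompressible. Suppose that $\partial A\setminus T$ becomes compressible after filling $T$ along either of two slopes at distance at least two. Then there is an incompressible annulus from $\partial A\setminus T$ to $T$, and its slope on $T$ is at distance one from both slopes.
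\end{thm}

The manifold $M$ may contain closed essential surfaces. The next lemma limits their effect on the character variety.

\begin{lemma}\label{lem:tree}
Suppose that $\Gamma$ acts on a tree without inversions and without a global fixed vertex, and that $\pi_1\partial M$ fixes a vertex. Then some edge is fixed by an intermediate slope but not by $\pi_1\partial M$.
\end{lemma}
\begin{proof}
Consider equivariant maps from the universal cover of $M$ to the tree which are transverse to the midpoints of edges and send each boundary plane to a vertex. Such a map has a non-empty closed dual surface $S\subset M$. Choose it to minimize the sum of the squares of the genera of the components of $S$, and then the number of components. By the standard modifications~\cite{CS83}, $S$ is incompressible and contains no sphere or boundary parallel torus.

Let $A$ be the component of $M$ cut along $S$ which contains $\partial M$. Since $S$ compresses in $M(\mu)$ and in $Y$, the boundaries of $A(\mu)$ and $A(r)$ are compressible. Theorem~\ref{thm:Wu} gives an annulus from a component $S_1$ of $\partial A\setminus\partial M$ to an intermediate slope on $\partial M$. Lifting the annulus shows that this slope fixes the edge $e$ dual to a lift of $S_1$.

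Suppose that $\pi_1\partial M$ fixes $e$. Let $A'$ be a regular neighborhood in $A$ of the union of $S_1$, the annulus and $\partial M$. Then $\pi_1A'$ fixes $e$, so we may change the map to send the lift of $A'$ to the other endpoint of $e$. This replaces $S_1$ by the frontier of $A'$, which has the same genus. As the slope of the annulus is at distance one from $\mu$, we have $A'(\mu)\cong S_1\times I$. Thus the new surface has a complementary component $\overline{A\setminus A'}\cong A(\mu)$ with compressible boundary. This contradicts minimality.
\end{proof}

\subsection{A family of quaternion algebras}
Let $\mathcal Q$ be the space of complex symmetric $3\times3$ matrices of rank at least two. For $Q\in\mathcal Q$, with adjugate $Q^\#$, define a product on $\HH_Q=\CC\oplus\CC^3$ by
\[\mathbf v\mathbf w=-\mathbf v\cdot Q^\#\mathbf w+Q(\mathbf v\times\mathbf w)\qquad(\mathbf v,\mathbf w\in\CC^3).\]
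The element $x+\mathbf v$ has {\em vector part} $\mathbf v$, {\em trace} $2x$ and {\em norm} $x^2+\mathbf v\cdot Q^\#\mathbf v$. Let $G_Q$ be the group of elements of norm one. A matrix $P\in GL_3$ induces an isomorphism $\HH_Q\to\HH_{Q'}$, where $Q'=PQP^T/\det P$, and all isomorphisms arise in this way.

Every $Q$ is equivalent to some $\diag(\tau,1,1)$. For this matrix, $\HH_Q$ is the algebra of arrays with product
\begin{equation}\label{eq:array}
\begin{pmatrix}A&B\\C&D\end{pmatrix}\begin{pmatrix}A'&B'\\C'&D'\end{pmatrix}
=\begin{pmatrix}AA'+\tau BC'&AB'+BD'\\CA'+DC'&\tau CB'+DD'\end{pmatrix}.
\end{equation}
For $\tau\neq0$ it is a matrix algebra, and $G_Q\cong SL_2(\CC)$. For every $\tau$, its center is $\CC$ and every element of $G_Q$ with trace other than $\pm2$ can be diagonalized. We may rescale $B$ and $C$ independently, at the cost of rescaling $\tau$.

For a finitely generated group $\Pi$, let $\X(\Pi)$ be the quotient by $GL_3$ of the scheme of pairs $(Q,\rho)$, where $\rho\colon\Pi\to G_Q$ is a homomorphism whose image spans $\HH_Q$. Requiring the vector parts of three given elements to be the standard basis gives a local slice. Hence the quotient map is a locally trivial principal bundle, defined over $\R$. A point of $\X(\Pi)$ is determined by the kernel of $\CC\Pi\to\HH_Q$, so $\X(\Pi)$ is separated. For the free group $F_g$, the space $\X(F_g)$ is smooth of dimension $3g-3$.

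Taking traces maps $\X(\Pi)$ to the $SL_2(\CC)$ character variety. The points with $Q$ invertible correspond bijectively to irreducible characters. If $\tau=0$, then the diagonal entries give a reducible character $\chi+\chi^{-1}$, and the off-diagonal entries give non-zero classes in $H^1(\Pi;\chi^2)$ and $H^1(\Pi;\chi^{-2})$. These classes, up to scale, determine the point.

\begin{rmk}\label{rmk:F2}
Let $F_2$ have generators $u_1,u_2$, whose images have vector parts $\mathbf v,\mathbf w$. The spanning condition says that $\mathbf v,\mathbf w,Q(\mathbf v\times\mathbf w)$ is a basis. In this basis $Q=Q_0\oplus(1)$, and $Q_0^\#$ is the Gram matrix of $\mathbf v,\mathbf w$ for the norm. Thus the traces of $u_1$, $u_2$ and $u_1u_2$ identify $\X(F_2)$, over $\R$, with an open subset of $\CC^3$ which contains the cube $(-2,2)^3$.
\end{rmk}

\begin{lemma}\label{lem:proper}
The trace map from $\X(\Gamma)$ to the character variety is proper.
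\end{lemma}
\begin{proof}
Take a sequence whose characters converge. Each of these is the character of a non-abelian representation into $SL_2(\CC)$: if $\tau=0$, discard the entries $C$.

Since $b_1(M)=1$, the representation variety has a three-dimensional tangent space at the trivial representation. Hence the only component through that point consists of the representations which factor through $\Z$. The union of the other components has closed image in the character variety, and this image misses the trivial character. The same holds after twisting by any homomorphism $\Gamma\to\{\pm1\}$. Therefore the limit character takes a value other than $\pm2$ on some element.

Diagonalize this element in~\eqref{eq:array}. The entries of the generators of $\Gamma$ then have $A_i$, $D_i$ and $\tau B_iC_j$ bounded, because these can be computed from traces. Rescale so that $(B_i)$ and $(C_i)$ are unit vectors. Then $\tau$ is bounded and a subsequence converges. The limit still spans its algebra.
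\end{proof}

\subsection{The boundary map}
At a point of $\X(\Gamma)$ write $\rho(\mu)=x+\m$. We have $\m\ne0$, since otherwise $\rho(\Gamma)$ would be cyclic modulo $\pm1$ and could not span $\HH_Q$. Let $\X(M)\subset\X(\Gamma)$ be the closed subscheme on which
\[\rho(\nu)=y+s\m\]
for some scalars $y$ and $s$. It contains all irreducible characters. Taking norms gives a map
\[\partial\colon\X(M)\to\B=\{(x,y,s): y^2+(1-x^2)s^2=1\}.\]
For each $\gamma\in\pi_1\partial M$ we have $\rho(\gamma)=y_\gamma+s_\gamma\m$, where $y_\gamma$ and $s_\gamma$ are polynomial functions on $\B$. In terms of eigenvalues $\lambda_\gamma$ on a common eigenvector,
\begin{equation}\label{eq:eigen}
y_\gamma=\frac{\lambda_\gamma+\lambda_\gamma^{-1}}2,\qquad s_\gamma=\frac{\lambda_\gamma-\lambda_\gamma^{-1}}{\lambda_\mu-\lambda_\mu^{-1}}.
\end{equation}
Note that $s_\gamma=0$ if and only if $\rho(\gamma)=\pm1$. Let $U\subset\B$ be the open set on which $s_\gamma\ne0$ for every intermediate slope $\gamma$.

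\begin{lemma}\label{lem:finite}
Let $z$ be a point of the smooth projective model of a curve in $\X(M)$, and suppose that $x$ is finite at $z$. Then $y$ and $s$ are finite at $z$. Moreover, either $z$ corresponds to a point of $\X(M)$, or $\partial(z)\notin U$.
\end{lemma}
\begin{proof}
If all traces are finite at $z$, then Lemma~\ref{lem:proper} applies. This covers curves of reducible characters, as $\mu$ generates $H_1(M;\mathbb Q)$.

Otherwise $z$ is an ideal point of a curve which is generically irreducible. The tautological representation gives an action of $\Gamma$ on the tree of lattices over a discrete valuation ring $\mathcal O$, with no global fixed vertex~\cite{CS83}. Since $\mu$ is not a boundary slope, all peripheral traces lie in $\mathcal O$, and $\pi_1\partial M$ fixes a vertex. Let $\gamma$ be the intermediate slope given by Lemma~\ref{lem:tree}. If $s_\gamma$ did not vanish at $z$, then
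\[\rho(\mu)=x+s_\gamma^{-1}(\rho(\gamma)-y_\gamma)\in\mathcal O[\rho(\gamma)].\]
So $\mu$ would fix every edge fixed by $\gamma$, which is impossible because $\mu$ and $\gamma$ generate $\pi_1\partial M$. Thus $s_\gamma(z)=0$, and both assertions follow.
\end{proof}

\begin{prop}\label{prop:curves}
The map $\partial$ is proper over $U$. If the image of a component of $\X(M)$ meets $U$ and is not a point, then that component is a curve on which $x$ is non-constant.
\end{prop}
\begin{proof}
Properness follows from Lemma~\ref{lem:finite} and the valuative criterion. The lemma also shows that $\partial$ is constant on any curve on which $x$ is constant. So for a component $Z$ as in the statement, $x$ is non-constant and $\partial(Z)$ is one-dimensional. The fibers of $\partial$ over $U$ are compact, so each contains finitely many characters. If $Z$ contains an irreducible character, this gives $\dim Z=1$.

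Otherwise, by Lemma~\ref{lem:proper}, $Z$ maps onto a closed curve of reducible characters. This curve contains some $\chi+\chi^{-1}$ with $\chi(\mu)=1$. A cocycle with coefficients $\chi^{\pm2}$ which vanishes on $\mu$ factors through a finite group, and so is a coboundary. Hence $\dim H^1(\Gamma;\chi^{\pm2})\le1$, the fiber of $Z$ over this character is a point, and again $\dim Z=1$.
\end{proof}

Let $X_1,\dots,X_k$ be the curves described in Proposition~\ref{prop:curves}, and let $\widetilde X_i$ be their smooth projective models. A {\em pole} will mean a pole of $x$ on some $\widetilde X_i$. Near a pole $z$ the eigenvalues are meromorphic. We choose them so that $\lambda_\mu$ has a pole, of order $b_z>0$, and we let $a_z\in\Z$ be the order of vanishing of $\lambda_\nu$. Then $a_z/b_z$ is a boundary slope~\cite{CS83}. In particular,
\begin{equation}\label{eq:notr}
qa_z-pb_z\ne0.
\end{equation}

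\section{The geometry of the real characters}\label{sec:real}
We now show that the real points of the curves $X_i$ carry a cycle which meets the curve $s_r=0$ with a constant sign, and we compute this intersection number.

\subsection{Orienting the real locus}
The signs are easiest to compare in a Heegaard splitting adapted both to $M$ and to the Seifert fibration. Let $L_0\subset Y$ be the core of the filling, and let $L_1,L_2,L_3$ be the exceptional fibers, made disjoint from $L_0$. Choose a Heegaard splitting $Y=H\cup_\Sigma H'$ of genus $g$, in which $H'$ is a boundary connected sum of solid tori $V_0,\dots,V_{g-1}$ and $V_j$ is a neighborhood of $L_j$ for $j\le3$.

Let $\gamma_j,\ell_j$ be a meridian and a longitude of $V_j$, with $\gamma_0=r$. For $j\le3$ we use a second basis $u_j,v_j$ of $\pi_1\partial V_j$. We take $(u_0,v_0)=(\mu,\nu)$. For $j=1,2,3$, we take $v_j$ to be the regular fiber $h$, and $u_j$ to be the boundary of a section over the pair of pants.

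A product of commutators, minus $1$, lies in the two-sided ideal generated by the elements $\mathbf v\mathbf w-\mathbf w\mathbf v=2Q(\mathbf v\times\mathbf w)$. Consequently, the vector part of the surface relator of $\Sigma$ has the form $Q\xi$, where $\xi$ is a $\CC^3$-valued polynomial in $Q$ and the $2g$ generators. Since $Q$ is generically invertible, $\xi$ is unique, and $P\in GL_3$ transforms it to $(\det P)P^{-T}\xi$. Let $\mathcal S\subset\X(F_{2g})$ be the locus where $\xi=0$ and the relator equals $1$.

\begin{lemma}\label{lem:smooth}
The map $\xi$ is a submersion along $\mathcal S$. Thus $\mathcal S$ is smooth of dimension $6g-6$.
\end{lemma}
\begin{proof}
For invertible $Q$ this is the usual smoothness at irreducible representations~\cite{Gol84}. In the model~\eqref{eq:array}, the relator has the form
$\left(\begin{smallmatrix}1+\tau E&B\\C&1+\tau E'\end{smallmatrix}\right)$,
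and $\xi$ is a linear change of coordinates of $(E-E',B,C)$. Fix $\tau=0$ and the diagonal entries of the generators, and vary their off-diagonal entries. Then $B$ and $C$ are non-zero linear functions of the upper and lower entries respectively, and their kernels are the cocycles for $\chi^{2}$ and $\chi^{-2}$. On pairs of cocycles, $E=-E'$ is, up to sign, the cup product
\[H^1(\Sigma;\chi^2)\times H^1(\Sigma;\chi^{-2})\to\CC.\]
This pairing is non-degenerate and our two classes are non-zero, so its differential does not vanish.
\end{proof}

We will use the following smooth subvarieties of $\mathcal S$. The equation $\xi=0$ holds on each of them because invertible $Q$ are dense there.
\begin{itemize}
\item The variety $\mathcal H=\X(\pi_1H)$, of dimension $3g-3$.
\item For $J\subset\{0,1,2,3\}$, the variety $\W_J$ of dimension $3g-3+|J|$. Here $\rho(\gamma_j)=1$ for $j\notin J$. For $j\in J$, the vector part $\m_j$ of $\rho(u_j)$ is non-zero and that of $\rho(v_j)$ is a multiple of it.
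\item For $\varepsilon\in\{\pm1\}^4$, the variety $\W^\varepsilon$ of dimension $3g-3$. Here $\rho(\gamma_j)=\varepsilon_j$ for $j\le3$ and $\rho(\gamma_j)=1$ for $j>3$.
\end{itemize}
As schemes, $\X(M)=\mathcal H\cap\W_{\{0\}}$.

We give each variety a volume form, before dividing by $GL_3$. Let $dQ$ be the standard form on $\mathcal Q$. Let $\omega$ be the invariant form on $G_Q$ which is standard at the identity. For $j\in J$ and $\gamma\in\pi_1\partial V_j$, write $\rho(\gamma)=y_\gamma+s_\gamma\m_j$ and put
\[\vartheta_\gamma=y_\gamma\,ds_\gamma-s_\gamma\,dy_\gamma.\]
With $Q$ and $\rho(u_j)$ fixed, $\vartheta_{v_j}$ is a nowhere zero form on the conic of possible values of $\rho(v_j)$. Each volume form is $dQ$ times the following.
\begin{itemize}
\item On $\mathcal H$, one factor $\omega$ for each free generator.
\item On $\W_J$ and $\W^\varepsilon$, a factor $\omega(u_j)\wedge\vartheta_{v_j}$ for each $j\in J$, and a factor $\omega(\ell_j)$ for every other $j$.
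\item On $\mathcal S$, one factor $\omega$ for each of the $2g$ generators, divided by $d\xi_1\wedge d\xi_2\wedge d\xi_3$.
\end{itemize}

A matrix $P$ multiplies $dQ$ by $(\det P)^{-2}$ and $\omega$ by $\det P$. It therefore multiplies the forms on $\mathcal H$, $\W_J$ and $\W^\varepsilon$ by $(\det P)^{g-2}$, and the form on $\mathcal S$ by $(\det P)^{2g-4}$. These factors cancel in an intersection of $\mathcal H$ with $\W_J$ or $\W^\varepsilon$. Hence such intersections in the real manifold $\mathcal S(\R)$ are oriented.

Let $n_i\geq 1$ be the intersection multiplicity of $\mathcal H$ and $\W_{\{0\}}$ along $X_i$.

\begin{prop}\label{prop:cycle}
There is an integral $1$-chain $\mathcal C$ on the real loci of the $\widetilde X_i$, with coefficients of absolute value at most $n_i$ on $\widetilde X_i$, whose image under $\partial$ is a locally finite cycle in $U(\R)$. Where $\mathcal H$ and $\W_{\{0\}}$ are transverse, $\mathcal C$ is the real locus with its intersection orientation.
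\end{prop}
\begin{proof}
Remove from $X_i$ its singular points and its intersections with other components. The remaining real points form finitely many arcs and circles. Slice $\W_{\{0\}}$ by a real hypersurface transverse to one of these. The slice meets $\mathcal H$ in an isolated point of complex multiplicity $n_i$, and we use the real local intersection number there as the coefficient. It is locally constant along the arc. Its absolute value is at most $n_i$, since a small real perturbation splits the point into $n_i$ transverse complex points.

Let $\Omega\subset U(\R)$ be a compact subsurface with generic boundary. By Proposition~\ref{prop:curves}, the part of $\W_{\{0\}}(\R)$ over $\Omega$ meets $\mathcal H(\R)$ in a compact set. So its boundary has intersection number zero with $\mathcal H(\R)$. Only the $X_i$ contribute to this number, which is thus the intersection number of the image of $\mathcal C$ with the boundary of $\Omega$.
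\end{proof}

\subsection{Characters of the Seifert fibered filling}
For $\gamma\in\pi_1\partial M$, define
\[\theta_\gamma=\arg(y_\gamma+\sqrt{-1}\,s_\gamma)\colon\B(\R)\to\R/2\pi\Z.\]
We co-orient the real curve $s_r=0$ by $d\theta_r$, which equals $\vartheta_r$ along this curve.

\begin{prop}\label{prop:signs}
Every point of $\X(M)$ with $s_r=0$ is real. At each such point $\mathcal H$ and $\W_{\{0\}}$ are transverse and $s_r$ has a simple zero on $\X(M)$. The oriented real locus crosses $s_r=0$ with the same sign at all of these points.
\end{prop}
\begin{proof}
We first describe the strategy. Each point in question lies in some $\mathcal H\cap\W^\varepsilon$. If we relax the relation at $L_0$, we recover the curve $\X(M)$. If instead we relax the relations at the exceptional fibers, we obtain the connected cube of Remark~\ref{rmk:F2}, in which signs are easy to compare. The first claim shows that relaxing a relation changes all signs in the same way. The second moves every point into the cube.

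\begin{claim}
Let $j\in J$. Along the locus $\rho(\gamma_j)=\pm1$ in $\W_J$, we have
\[\omega(\ell_j)\wedge\vartheta_{\gamma_j}=\pm s_{\ell_j}^2\;\omega(u_j)\wedge\vartheta_{v_j}\]
for each fixed $Q$, where the sign depends only on the two bases of $\pi_1\partial V_j$.
\end{claim}
\begin{proof}[Proof of Claim]
By density we may assume that $Q$ is invertible and that $\rho(u_j)$ is diagonalizable. Write the images of $u_j,v_j,\ell_j,\gamma_j$ as $e^{\alpha I},e^{\beta I},e^{\alpha'I},e^{\beta'I}$, where $I^2=-1$, and let $dI$ be the invariant area form on the quadric of such $I$. Then $\omega(u_j)=\sin^2\alpha\,d\alpha\wedge dI$, and similarly for $\ell_j$. Modulo $d\alpha$ we have $\vartheta_{v_j}=d\beta/\sin\alpha$. Where $\sin\beta'=0$ we have $\vartheta_{\gamma_j}=d\beta'/\sin\alpha$. The claim follows, since $d\alpha'\wedge d\beta'=\pm d\alpha\wedge d\beta$ and $s_{\ell_j}=\sin\alpha'/\sin\alpha$.
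\end{proof}

On this locus $s_{\ell_j}\ne0$, because $\m_j\ne0$. So $s_{\ell_j}^2$ is positive at real points.

Let $N$ be the exterior of $L_0\cup\dots\cup L_3$ in $Y$. Twisting by a homomorphism $\pi_1N\to\{\pm1\}$ preserves $\mathcal S$ and $\mathcal H$ and permutes the $\W^\varepsilon$. It preserves their real structures and volume forms, since it acts by translations in $G_Q$ and leaves $\xi$ unchanged. Hence it preserves transversality and signs of points of $\mathcal H\cap\W^\varepsilon$.

\begin{claim}
Any point of $\mathcal H\cap\W^\varepsilon$ can be twisted so that $\rho(r)=\rho(h)=1$. The traces of $u_1,u_2,u_3$ then lie in $(-2,2)$.
\end{claim}
\begin{proof}[Proof of Claim]
The exceptional fibers generate $H_1(Y)$. So no class in $H_2(Y;\Z/2)$ pairs non-trivially with $L_0$ and trivially with $L_1,L_2,L_3$. This means that $r\ne0$ in $H_1(N;\Z/2)$, and we can twist to arrange $\rho(r)=1$. Now $\rho$ factors through the group $F_2\times\langle h\rangle$ of the complement of the exceptional fibers. The center of $\HH_Q$ is $\CC$, so $\rho(h)=\pm1$, and a second twist gives $\rho(h)=1$.

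For $j=1,2,3$ the meridian has the form $\gamma_j=k_ju_j+k'_jh$, with $k_j\ne0$. Thus $\rho(u_j)$ has finite order. It is not $\pm1$, since $\HH_Q$ is not generated by one element. Therefore its trace lies in $(-2,2)$.
\end{proof}

Consider the intersection $\mathcal H\cap\W_{\{1,2,3\}}$. By Remark~\ref{rmk:F2}, its real locus contains the cube $(-2,2)^3$, on which $\rho(h)=1$. A first-order deformation of $\rho(h)$ must be central and of trace zero, so it vanishes. The intersection therefore has a three-dimensional tangent space along the cube, and is transverse there. As the cube is connected, the intersection orientation is a constant sign times $d\alpha_1\wedge d\alpha_2\wedge d\alpha_3$, where $u_j$ has trace $2\cos\alpha_j$ and $0<\alpha_j<\pi$.

Locally, $\W^\varepsilon$ is cut out of $\W_{\{1,2,3\}}$ by the equations $s_{\gamma_j}=0$. At a solution in the cube we have $\vartheta_{\gamma_j}=k_j\,d\alpha_j/\sin\alpha_j$. These three forms are independent, and their product has a constant sign. By the two claims, all points of all the intersections $\mathcal H\cap\W^\varepsilon$ are real and transverse, and have the same sign.

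Finally, the locus $s_r=0$ in $\W_{\{0\}}$ is an open part of $\W^{(1,1,1,1)}\cup\W^{(-1,1,1,1)}$. The first claim with $j=0$ now gives the proposition.
\end{proof}

After reversing $\mathcal C$ if necessary, we assume that these crossings are all positive. Note that $s_r$ does not vanish on $\B\setminus U$, since $r$ and an intermediate slope generate $\pi_1\partial M$ while $s_\mu=1$. By Lemma~\ref{lem:finite}, Proposition~\ref{prop:signs} thus applies to every zero of $s_r$ on $\widetilde X_i$ at which $x$ is finite.

\subsection{Distance at least three}
In this subsection we suppose that $q\ge3$. All sums over $z$ are taken over the poles of all the $\widetilde X_i$, and $n_z=n_i$ for $z\in\widetilde X_i$. By~\eqref{eq:eigen}, the degree of $y$, counted with multiplicities, is
\[d=\sum_z n_z|a_z|.\]

For $-1<c<1$, the set $y=c$ in $\B(\R)$ consists of the two arcs $s=\pm\sqrt{(1-c^2)/(1-x^2)}$, $|x|<1$. We co-orient them in the direction of increasing $\theta_\nu$ at fixed $x$. For generic $c$, let $\Phi$ be their intersection number with the image of $\mathcal C$.

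\begin{lemma}\label{lem:hyperbolic}
We can choose $c$ so that $\Phi<d$.
\end{lemma}
\begin{proof}
A lift of the holonomy of $M$ has a non-real character with $y=\pm1$. By Thurston's hyperbolic Dehn surgery theorem it lies on a curve on which $y$ is non-constant, and no $s_\gamma$ with $\gamma\neq0$ vanishes identically (see~\cite[Proposition~1.1.1]{CGLS}). This curve is one of the $X_i$. By the open mapping theorem it contains a non-real point with $y=c$, for every $c$ close to the value $\pm1$ above. Such a point contributes to $d$ but not to $\Phi$. Each real point contributes at least as much to $d$ as to $\Phi$, by Proposition~\ref{prop:cycle}.
\end{proof}

Fix such a $c$. A real point of $\widetilde X_i$ has two real half-branches. For a half-branch $e$, let $w_e$ be the coefficient of $\mathcal C$ when $e$ is oriented towards that point. For a pole $z$, put
\[\epsilon_z=\frac12\sum_{e\text{ at }z}w_e\sgn(x|_e),\]
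with $\epsilon_z=0$ if $z$ is not real. Then $|\epsilon_z|\le n_z\le n_zb_z$. We compare $d-\Phi$ in two ways with
\[\Lambda=\sum_{a_z>0}(n_zb_z-\epsilon_z).\]
Both comparisons use the same principle. If a function is locally constant off a co-oriented curve, then the sum of its jumps along a locally finite cycle equals the weighted sum of its values on the ends of the cycle.

The map $(x,\theta_\nu)$ identifies $\B(\R)$ with the open annulus $\{|x\sin\theta_\nu|<1\}$. In the universal cover, the lifts of the arcs $y=c$ bound strips, each containing exactly one line $\theta_\nu=\kappa\pi$. We regard $\kappa$ as an integer-valued function, which increases by one across each arc. The arcs lie in $|x|<1$. For $|x|>1$, choose eigenvalues with $|\lambda_\mu|>1$. Then $y_\gamma\neq0$, and~\eqref{eq:eigen} gives
\begin{equation}\label{eq:sign}
\sgn\tan\theta_\gamma=\sgn(x)\,\sgn\log|\lambda_\gamma|.
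\end{equation}

\begin{lemma}\label{lem:lower}
We have $d-\Phi\ge\Lambda$.
\end{lemma}
\begin{proof}
Curves on which $s\equiv0$ contribute nothing to $d$, $\Phi$ or $\Lambda$, so we omit them. The image of $\mathcal C$ is a locally finite cycle in $\{s\ne0\}\subset U(\R)$. On this set the function $\sigma=-\sgn(\theta_\nu-\kappa\pi)$ jumps by $2$ across $y=c$. Hence
\[2\Phi=\sum_e w_e\,\sigma(e),\]
where $e$ runs over the half-branches at poles, and at the zeros of $s$ where $x$ is finite.

At a pole $z$, the function $s$ has a pole of order at most $|a_z|-b_z$, a negative order meaning a zero. So it has at most $\sum n_z(|a_z|-b_z)$ other zeros, counted with the multiplicities $n_i$. This bounds their contribution to $\Phi$. By~\eqref{eq:sign}, a pole with $a_z>0$ has $\sigma=\sgn x$ on its half-branches, and contributes $\epsilon_z$. Any other pole contributes at most $n_z\le n_zb_z$. Adding these up gives $\Phi\le d-\Lambda$.
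\end{proof}

\begin{lemma}\label{lem:upper}
We have $q(d-\Phi)\le(p+1)\Lambda$.
\end{lemma}
\begin{proof}
Let $N_r$ be the number of zeros of $s_r$ on the $\widetilde X_i$ at which $x$ is finite. These zeros are simple and lie on curves with $n_i=1$. Counting poles with~\eqref{eq:eigen} and~\eqref{eq:notr}, we get
\begin{equation}\label{eq:complex}
N_r=\sum_z n_z\big(|qa_z-pb_z|-b_z\big).
\end{equation}
By Proposition~\ref{prop:signs}, $N_r$ is also the intersection number of the image of $\mathcal C$ with $s_r=0$. We now compute this number.

On the circle $x=0$ we have $\m^2=-1$. So we can lift $\theta_r$ to the universal cover in such a way that $\theta_r=q\theta_\nu+p\pi/2$ when $x=0$. Along the line $\theta_\nu=\kappa\pi$ we have $\rho(r)=(-1)^{q\kappa}\rho(\mu)^p$. For $x=\cos t$ with $0<t<\pi$,
\[\rho(\mu)^p=\cos pt+\frac{\sin pt}{\sin t}\,\m.\]
It follows that along this line $\theta_r-q\kappa\pi$ stays in $(0,p\pi)$, tending to $0$ as $x\to+\infty$ and to $p\pi$ as $x\to-\infty$. Since $y_r\ne0$ for $|x|>1$, the value of $\theta_r-q\kappa\pi$ is within $\pi/2$ of $0$ throughout $x>1$, and within $\pi/2$ of $p\pi$ throughout $x<-1$.

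Now consider the function
\[\phi=\left\lfloor\frac{\theta_r}{\pi}\right\rfloor-q\kappa-\frac{p-1}2,\]
which descends to $\B(\R)$. It jumps by $1$ across $s_r=0$ and by $-q$ across $y=c$. Let $\delta_z=\sgn(qa_z-pb_z)$. As $\lambda_r$ vanishes to order $qa_z-pb_z$ at a pole $z$, equation~\eqref{eq:sign} shows that
\[\phi=-\sgn(x)\,\frac{p+\delta_z}2\]
on the half-branches at $z$. If $p>1$, then $U=\B$ and the cycle has no other ends. If $p=1$, it may also have ends on $s=0$, but $\phi$ vanishes near that curve. Therefore
\begin{equation}\label{eq:real}
N_r-q\Phi=-\sum_z(p+\delta_z)\,\epsilon_z.
\end{equation}

Combining~\eqref{eq:complex} and~\eqref{eq:real}, and dropping the subscripts, we find
\[q(d-\Phi)=\sum_z\Big(n\big(q|a|-|qa-pb|+b\big)-(p+\delta)\epsilon\Big).\]
The summand equals
\[
\begin{cases}
-(p-1)(nb+\epsilon)&\text{if }a\le0,\\
(p+1)(nb-\epsilon)-2\big(n(pb-qa)-\epsilon\big)&\text{if }0<qa<pb,\\
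(p+1)(nb-\epsilon)&\text{if }qa>pb.
\end{cases}
\]
Since $|\epsilon|\le n$, it is at most $0$ in the first case and at most $(p+1)(nb-\epsilon)$ in the other two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $q\ge3$. Lemmas~\ref{lem:lower} and~\ref{lem:upper} give
\[q(d-\Phi)\le(p+1)(d-\Phi).\]
By Lemma~\ref{lem:hyperbolic}, we get $q\le p+1\le q/2+1$, a contradiction.
\end{proof}

\subsection{Distance two}
When $q=2$, Proposition~\ref{prop:signs} has a different consequence: a certain function on the character variety takes real values only at real points.

\begin{proof}[Proof of Proposition~\ref{prop:two}]
The intermediate slopes are $\alpha=\nu$ and $\beta=\nu+\mu$, and $r=\alpha+\beta$. Let $f=s_\beta/s_\alpha$. From~\eqref{eq:eigen} we obtain $s_\beta^2-s_\alpha^2=s_r$, so that
\[f^2-1=s_r/s_\alpha^2.\]

At a pole $z$ we have $|a_z|\ne|a_z-b_z|$, by~\eqref{eq:notr}. Hence $s_\alpha$ and $s_\beta$ have different orders at $z$, and $f(z)\in\{0,\infty\}$. The same is true at points over $\B\setminus U$, where exactly one of $s_\alpha,s_\beta$ vanishes. Thus $f$ is non-constant on each $\widetilde X_i$, and all points with $f\ne0,\infty$ lie over $U$. By Proposition~\ref{prop:cycle}, the intersection number of $\mathcal C$ with $f=t$ is constant for generic $t>0$, and also for generic $t<0$.

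The points with $f=\pm1$ are those with $\rho(r)=\mp1$. At such points $\vartheta_r=-2s_\alpha^2\,df$. By Proposition~\ref{prop:signs} they are simple and real, and they all count with the same sign. So both intersection numbers have absolute value $\sum_i n_i\deg(f|\widetilde X_i)$. It follows that for generic real $t$, every point with $f=t$ is real.

Suppose that $M(\alpha)$ is hyperbolic. A lift of its holonomy gives a non-real point of $\X(M)$, which by local rigidity is isolated in the set $s_\alpha=0$. Every component of $\X(M)=\mathcal H\cap\W_{\{0\}}$ has positive dimension. So this point lies on one of the curves $X_i$, and $f$ has a pole there. There are then non-real points with $f=t$ for all large real $t$, a contradiction. The argument for $\beta$ is the same, with a zero of $f$ in place of the pole.
\end{proof}

\end{document}
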